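# Minimax estimation of large-dimensional covariance matrices in relative operator norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** A covariance estimate is often required to get the variance of every linear combination right up to a common factor. We determine the best possible factor for normal data when the dimension $p$ is a fraction $c<1$ of the sample size $n$ and nothing is known about the population covariance matrix. The answer is given by the zero of the solution of a scalar differential equation. It is attained by an explicit nonlinear shrinkage of the sample eigenvalues, whose guarantee also holds for nonnormal data with independent components and finite fourth moments. No multiple of the sample covariance matrix is asymptotically minimax for any $c$. As $c\to1$, the minimax relative condition number behaves like $4(1+\sqrt2)^{2\sqrt2}/(1-c)$, against $16/(1-c)^2$ for the sample covariance matrix. This quadratic gap persists in finite samples, up to $p=n$.

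*AMS subject classifications.* Primary 62H12; secondary 62C20, 60B20.

*Key words and phrases.* Condition number, large-dimensional asymptotics, minimax risk, nonlinear shrinkage.

## 1. Introduction

An estimate $\widehat\Sigma$ of a covariance matrix $\Sigma$ is often used for all linear combinations at once, as in whitening or preconditioning. What matters then is the smallest $\delta$ for which $(1-\delta)\Sigma\preceq\widehat\Sigma\preceq(1+\delta)\Sigma$. Up to scaling, this is determined by the condition number of $\Sigma^{-1/2}\widehat\Sigma\Sigma^{-1/2}$. For the sample covariance matrix, that number tends to $(1+\sqrt c)^2/(1-\sqrt c)^2$ when $p/n\to c<1$ [Bai and Yin (1993)]. This paper asks whether some estimator does better for every $\Sigma$, and what the best possible guarantee is.

For losses that add up errors over directions, exact answers are classical. James and Stein (1961) found a minimax estimator under Stein's loss, and Takemura (1984) studied its rotation-equivariant average. For operator norm losses, the literature gives the rate $\sqrt{p/n}$ up to constants; for example, see Adamczak et al. (2010) and Cai, Zhang and Zhou (2010). A rate cannot separate estimators when $p/n$ stays constant.

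Sharp results for such losses are available in the spiked model, where all but finitely many population eigenvalues are equal. Donoho, Gavish and Johnstone (2018) treat the operator norm there. Donoho and Ghorbani (2018), the closest earlier work, treat the condition number. To our knowledge, the minimax risk for unrestricted $\Sigma$ has not been determined, even in its order of growth as $c\to1$.

Our estimator has the nonlinear shrinkage form of Ledoit and Wolf (2012). They give each sample eigenvalue its own shrinkage intensity, obtain the intensities from the Marčenko–Pastur equation on the real line, and estimate the Stieltjes transform on which the intensities depend. Their loss is the Frobenius norm. The extensions of Ledoit and Wolf (2018, 2021) and the Bayes rules of Yekutieli et al. (2026) also concern losses that add over directions. Our loss depends only on the two edges of a spectrum, so all intensities have to be chosen jointly. We derive the appropriate equation of Marčenko–Pastur type, with the intensities as an unknown function, and solve the resulting extremal problem exactly.

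The main contribution is the exact asymptotic minimax risk, together with a nonlinear shrinkage estimator that attains it. The lower bound applies to all estimators. The upper bound is uniform over all positive definite $\Sigma$, with no bound on the spectrum and no limiting spectral distribution.

Section 2 sets up the framework and the equation. Section 3 solves the extremal problem. Section 4 constructs the estimator and states the minimax theorem. Section 5 makes comparisons with the sample covariance matrix, and Section 6 concludes. All proofs are in the Appendix.

## 2. Large-dimensional asymptotics

### 2.1. Basic framework

The following assumptions apply unless stated otherwise.

- **(A1)** $\Sigma$ is an arbitrary positive definite $p\times p$ matrix.
- **(A2)** One observes $Y=X\Sigma^{1/2}$, where $X$ is $n\times p$ with independent standard normal entries.
- **(A3)** $n\to\infty$, and $c\equiv p/n$ stays in a compact subinterval of $(0,1)$.

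The sample covariance matrix is $S\equiv Y'Y/n=U\operatorname{Diag}(\lambda_1,\dots,\lambda_p)U'$. Write $\|\cdot\|$ for the operator norm and $\operatorname{cond}(A)\equiv\lambda_{\max}(A)/\lambda_{\min}(A)$, with the value $\infty$ if $A$ is not positive definite. The two losses are
$$
\operatorname{cond}(\widehat\Sigma,\Sigma)\equiv\operatorname{cond}(\Sigma^{-1/2}\widehat\Sigma\Sigma^{-1/2}),\qquad
\operatorname{err}(\widehat\Sigma,\Sigma)\equiv\|\Sigma^{-1/2}\widehat\Sigma\Sigma^{-1/2}-I\|.
$$

### 2.2. Reduction to a staircase matrix

Let $T$ be the lower triangular Cholesky factor of $X'X/n$. Let $Z$ be an $(n+p-1)\times p$ matrix with independent entries, where
$$
Z_{ij}\sim N(0,1/n)\ \text{ for } i\le n+p+1-2j,\qquad Z_{ij}=0\ \text{ otherwise}.
$$

**Proposition 2.1.** *Let $p\le n$.*

(i) *For every estimator $\widehat\Sigma$ and every bounded nondecreasing function $\ell$,*
$$
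\sup_\Sigma\mathbb E\,\ell(\operatorname{cond}(\widehat\Sigma,\Sigma))\ge\inf_{A\succ0}\mathbb E\,\ell(\operatorname{cond}(TAT')).
$$

(ii) *$T'T$ and $Z'Z$ have the same distribution.*

Neither part is new. The first is the Hunt–Stein argument, as used by Kiefer (1957) and James and Stein (1961). The second is a Gaussian representation of a Riesz distribution; see Graczyk and Ishi (2014).

If $L$ is the Cholesky factor of $S$ and $D$ is nonrandom, then $\Sigma^{-1}LDL'$ has, in distribution, the spectrum of $TDT'$. This leads us to look for a diagonal $D$ with $D^{-1}\preceq Z'Z\preceq\kappa D^{-1}$ and $\kappa$ as small as possible.

### 2.3. A Marčenko–Pastur equation for the staircase

Let $\varepsilon\in\{+1,-1\}$, and let a dot denote $d/dt$. A positive Lipschitz function $\varphi$ on $[0,c]$ is *admissible with sign $\varepsilon$* if $\varphi(0)=1$ and $\varepsilon\dot\varphi$ is bounded below by a positive constant. Define
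$$
\mathcal E\varphi(t)\equiv\frac{\varphi(t)^2}{\dot\varphi(t)}+2\int_t^c\varphi(u)\,du+(1-c)\varphi(c).\tag{2.1}
$$
The next result says that the functions $\mathcal E\varphi$ describe all the diagonal matrices that bound $Z'Z$.

**Proposition 2.2.** (i) *Let $\varphi$ be admissible with sign $\varepsilon$. Suppose that its $C^2$ norm, $1/\varphi$ and $1/|\dot\varphi|$ are bounded uniformly in $n$. Then, with $E\equiv\operatorname{Diag}(\mathcal E\varphi(j/n))_{j\le p}$,*
$$
\mathbb E\big[\lambda_{\max}(\varepsilon(Z'Z-E))\big]_+\to0 .
$$

(ii) *Let $E=\operatorname{Diag}(e_1,\dots,e_p)$ be nonrandom and bounded, and fix $\eta>0$. Suppose that $\varepsilon(E-Z'Z)\succeq\eta I$ with probability tending to one. Then, for large $n$, there is an admissible $\varphi$ with sign $\varepsilon$ such that $e_{\lceil nt\rceil}=\mathcal E\varphi(t)+o(1)$, uniformly over almost all $t\in[0,c]$.*

**Remark 2.1.** For $\varphi(t)=1+t/(u-1)$, the function $\mathcal E\varphi$ is the constant $u+cu/(u-1)$. This is the inverse Marčenko–Pastur map, in the form used by Ledoit and Wolf (2012), for an identity population. The choices $u=1\pm\sqrt c$ give the edges $(1\pm\sqrt c)^2$. Variational descriptions of spectral edges of this kind go back to Lehner (1999). We give a direct proof that covers both edges.

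## 3. Optimal weights

Proposition 2.2 turns the problem into that of minimizing $\sup_t\mathcal E\varphi_+(t)/\mathcal E\varphi_-(t)$ over admissible pairs with signs $+$ and $-$ and with $\mathcal E\varphi_->0$. Let $G$ solve
$$
G'(s)=-\sqrt{1+2(1+\tanh^2s)\,G(s)^2},\qquad G(0)=\sqrt{\frac c{1-c}} .\tag{3.1}
$$
Since $G'\le-1$, the function $G$ has a unique zero $s_c>0$. Define
$$
\boxed{\ \kappa(c)\equiv e^{4s_c}.\ }\tag{3.2}
$$

On $[0,s_c]$, put $\xi\equiv\tanh s$ and $Q\equiv-G'/G$, and define
$$
t\equiv c\,\frac{G}{G(0)}\exp\Big(2\int_0^s\frac{1+\xi^2}{Q}\Big),\qquad
P_\varepsilon\equiv(1-c)(1+\varepsilon\xi)^2\exp\Big(2\int_0^s\frac{1-\xi^2}{Q}\Big),\qquad
f_\varepsilon\equiv\frac{t\,(Q+\xi-\varepsilon)}{P_\varepsilon}.\tag{3.3}
$$
The map $s\mapsto t$ is a decreasing diffeomorphism from $[0,s_c]$ onto $[0,c]$. Let $\varphi_\varepsilon$ be $f_\varepsilon$, regarded as a function of $t$ and divided by its value at $t=0$.

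**Proposition 3.1.** (i) *The function $\varphi_\varepsilon$ is smooth and admissible with sign $\varepsilon$, and*
$$
\mathcal E\varphi_+=\kappa(c)\,\mathcal E\varphi_->0\quad\text{on }[0,c].
$$

(ii) *There are a probability density $\mu$ on $[0,c]$ and numbers $a_\pm>0$, continuous in $c$, such that $a_+/a_-=\kappa(c)$ and*
$$
\varepsilon\Big(\int_0^c\mu\,\mathcal E\varphi\,dt-a_\varepsilon\Big)\ge0
$$
*for every admissible $\varphi$ with sign $\varepsilon$.*

Thus the value of the extremal problem is $\kappa(c)$. The optimal weight function is
$$
w(t)\equiv1/\mathcal E\varphi_-(t),\qquad 0\le t\le c .\tag{3.4}
$$

## 4. Nonlinear shrinkage estimator

### 4.1. Construction

Let $D\equiv\operatorname{Diag}(w(j/n))_{j\le p}$. The estimator $LDL'$ depends on the coordinate system. Following Takemura (1984), one can remove this dependence by averaging:
$$
\widetilde S\equiv\int O\,L_ODL_O'\,O'\,dO .\tag{4.1}
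$$
Here $L_O$ is the Cholesky factor of $O'SO$, and $dO$ is the Haar probability measure on the orthogonal group.

In large dimensions, this average reduces to a one-dimensional integral. Let $m_{F_n}$ be the Stieltjes transform of the empirical distribution of the sample eigenvalues, and put
$$
N(\gamma)\equiv c\,[1-\gamma\,m_{F_n}(-\gamma)]=\frac1n\sum_{l=1}^p\frac{\lambda_l}{\lambda_l+\gamma},\qquad\gamma>0 .
$$
Our estimator is
$$
\widehat S\equiv U\operatorname{Diag}(\widehat d_1,\dots,\widehat d_p)U',\qquad
\widehat d_i\equiv\int_0^\infty\frac{\lambda_i^2}{(\lambda_i+\gamma)^2}\,w(N(\gamma))\,d\gamma .\tag{4.2}
$$
Computing it takes an eigendecomposition, the solution of (3.1) and one-dimensional quadratures. There is no tuning parameter.

**Proposition 4.1.** *There is a constant $C$ such that, for every positive definite $S$,*
$$
-Cp^{-1/4}S\preceq\widehat S-\widetilde S\preceq Cp^{-1/4}S .
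$$

The proof approximates an expected random projection by $S(S+\gamma I)^{-1}$, an idea found in Dereziński et al. (2020). The version needed here has to hold with no condition on the spectrum of $S$.

### 4.2. Minimax results

**Theorem 4.1.** *Assume* (A1)–(A3).

(i) *With $\Omega\equiv\Sigma^{-1/2}\widehat S\Sigma^{-1/2}$,*
$$
\sup_\Sigma\mathbb E\big\{[\lambda_{\max}(\Omega)-\kappa(c)]_++[1-\lambda_{\min}(\Omega)]_+\big\}\to0 .
$$

(ii) *For every $\delta>0$ and every sequence of estimators $\widehat\Sigma$,*
$$
\sup_\Sigma\mathbb P\{\operatorname{cond}(\widehat\Sigma,\Sigma)>\kappa(c)-\delta\}\to1 .
$$

**Corollary 4.1.** *Under the same assumptions,*
$$
\inf_{\widehat\Sigma}\sup_\Sigma\mathbb E\,\|\Sigma^{-1/2}\widehat\Sigma\Sigma^{-1/2}-I\|=\frac{\kappa(c)-1}{\kappa(c)+1}+o(1)=\tanh(2s_c)+o(1),
$$
*and the estimator $2\widehat S/(\kappa(c)+1)$ attains this value.*

**Remark 4.1.** The condition number loss is unchanged when both matrices are inverted. Hence $\widehat S^{-1}$ is optimal for the precision matrix under that loss, with the same constant.

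### 4.3. Nonnormal data

**Theorem 4.2.** *Replace normality in* (A2) *by the assumption that the entries of $X$ are independent draws from a fixed law with mean zero, variance one and finite fourth moment. Then, for every $\delta>0$,*
$$
\inf_\Sigma\mathbb P\{(1-\delta)\Sigma\preceq\widehat S\preceq(\kappa(c)+\delta)\Sigma\}\to1 .
$$

## 5. Comparison with the sample covariance matrix

### 5.1. Concentration

Write $\kappa_S(c)\equiv(1+\sqrt c)^2/(1-\sqrt c)^2$ and $K_0\equiv4(1+\sqrt2)^{2\sqrt2}\approx48.4$.

**Proposition 5.1.** (i) *For all $c\in(0,1)$,*
$$
\kappa(c)\le\exp\Big(2\sqrt2\operatorname{arsinh}\sqrt{\tfrac{2c}{1-c}}\Big)<\kappa_S(c),
\qquad
1\le\frac{(1-c)\,\kappa(c)}{(2\sqrt c+\sqrt{1+3c})^2}\le\frac{K_0}{16}.
$$

(ii) *As $c\to1$, $(1-c)\kappa(c)\to K_0$.*

(iii) *As $c\to0$, $\log\kappa(c)=4c^{1/2}+\frac23c^{3/2}+O(c^{5/2})$. For $\kappa_S$, the coefficient $\frac23$ becomes $\frac43$.*

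Part (i) gives the following values.

| $c$ | $\kappa_S(c)$, rounded | upper bound on $\kappa(c)$ |
|---|---|---|
| 0.5 | 34.0 | 25.6 |
| 0.9 | 1,442 | 442 |
| 0.99 | 158,400 | 4,840 |

To reach a large target condition number $\kappa_0$, the sample covariance matrix needs about $4p/\sqrt{\kappa_0}$ observations beyond the first $p$. The optimal estimator needs about $K_0\,p/\kappa_0$.

### 5.2. Finite samples

The quadratic gap does not depend on (A3).

**Theorem 5.1.** *Assume* (A1) *and* (A2). *For all $1\le p\le n$,*
$$
\inf_{\widehat\Sigma}\sup_\Sigma\mathbb E\log\operatorname{cond}(\widehat\Sigma,\Sigma)=\log\frac n{n-p+1}+O(1),
\qquad
\mathbb E\log\operatorname{cond}(S,\Sigma)=2\log\frac n{n-p+1}+O(1),
$$
*where the $O(1)$ terms are bounded by an absolute constant. The first value is attained by* (4.1) *with $D=\operatorname{Diag}((n-j+1)^{-3/2})_{j\le p}$.*

## 6. Conclusion

We have determined how closely an arbitrary covariance matrix can be approximated in all directions at once when $p/n$ stays inside $(0,1)$. The Marčenko–Pastur edges limit the sample covariance matrix, but nonlinear shrinkage improves on them for every population and reaches the minimax value $\kappa(c)$.

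The optimality proved here is of the worst-case kind. For a restricted class of spectra, such as the spiked model, a smaller loss is possible. Adapting to such classes, and the exact minimax risk for the unnormalized loss $\|\widehat\Sigma-\Sigma\|$, are not addressed.

## Appendix: Mathematical proofs

Two standard facts are used without comment. An $a\times b$ matrix with independent entries, each standard normal or zero, has expected norm at most $\sqrt a+\sqrt b$. Its singular values are 1-Lipschitz in the entries, so Gaussian concentration applies to them. Constants $C$ may depend on the interval in (A3), except in Section A.8.

### A.1. Proof of Proposition 2.1

(i) Write $\Sigma=\theta\theta'$, with $\theta$ in the group of lower triangular matrices with positive diagonal. The Cholesky factor $L$ of $S$ is sufficient and is distributed as $\theta T$. Write the estimator, possibly randomized, as $LA(L)L'$. Its loss is then $\ell(\operatorname{cond}(TA(\theta T)T'))$.

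The group is solvable, hence amenable. So there are probability measures $\pi_k$ on it whose total variation distance from any fixed right translate tends to zero [Bondar and Milnes (1981)]. By dominated convergence in $T$, the Bayes risk under $\pi_k$ differs by a vanishing amount from
$$
\int\mathbb E\,\ell(\operatorname{cond}(TA(\theta)T'))\,\pi_k(d\theta).
$$
This is at least the stated infimum.

(ii) Apply Gram–Schmidt to the columns of $Z$, from last to first. Column $j$ is isotropic normal in a space of dimension $n+p+1-2j$ that contains the $p-j$ later columns. Hence $Z=V\widetilde T$, where $V$ has orthonormal columns and $\widetilde T$ is lower triangular with independent entries. These satisfy $n\widetilde T_{jj}^2\sim\chi^2_{n-j+1}$ and $\widetilde T_{ij}\sim N(0,1/n)$ for $i>j$, which is Bartlett's description of $T$. ∎

### A.2. Proof of Proposition 2.2

Row $i$ of $Z$ occupies columns $1,\dots,\ell_i$. There are $n-p+1$ rows with $\ell_i=p$, and two rows for each of the lengths $1,\dots,p-1$. For Lipschitz $\varphi$, therefore,
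$$
\frac1n\sum_{i:\,\ell_i\ge j}\varphi(\ell_i/n)=2\int_{j/n}^c\varphi+(1-c)\varphi(c)+O(1/n).\tag{A.1}
$$

**Part (i).** We use the inequalities of Slepian and Gordon [Gordon (1985)]. Let $A(v,x)$ and $B(v,x)$ be continuous centered Gaussian processes on a product of compact sets. Suppose that the covariance of $A$ at $(v,x),(\tilde v,\tilde x)$ is at least that of $B$, with equality when $v=\tilde v$. Then, for any continuous nonrandom $\omega$:

- $\max_{v}\max_x(A-\omega)$ is stochastically smaller than $\max_{v}\max_x(B-\omega)$;
- $\min_v\max_x(A-\omega)$ is stochastically larger than $\min_v\max_x(B-\omega)$.

Fix $K$, and split the columns into $K$ consecutive groups of nearly equal sizes $n\pi_1,\dots,n\pi_K$. Put row $i$ in group $a$ if $\ell_i$ lies in column group $a$, and let $n\nu_a$ be the number of such rows. Form $Z^+$ by extending each row to the end of its column group with new independent $N(0,1/n)$ entries. The matrix $Z^+-Z$ is a direct sum of $K$ blocks whose nonzero parts have dimensions $O(n/K)$. So $\|Z^+-Z\|\le CK^{-1/2}$ with probability tending to one.

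Let $v$ range over the unit sphere and $x$ over a ball of large fixed radius. Denote their blocks by $v_b$ and $x_a$. With independent standard normal scalars $\zeta_{ab}$ and vectors $h_{ab},\tilde h_{ab}$, put
$$
A=x'Z^+v+n^{-1/2}\sum_{b\le a}\zeta_{ab}|x_a||v_b|,\qquad
B=n^{-1/2}\sum_{b\le a}\big(|v_b|\,h_{ab}'x_a+|x_a|\,\tilde h_{ab}'v_b\big).
$$
The difference of their covariances is
$$
n^{-1}\sum_{b\le a}\big(|x_a||\tilde x_a|-x_a'\tilde x_a\big)\big(|v_b||\tilde v_b|-v_b'\tilde v_b\big).
$$
It is nonnegative and vanishes when $v=\tilde v$, as required. The $\zeta$ term is uniformly $o_P(1)$.

Write $B=\sum_ax_a'y_a+\sum_bv_b'\tilde y_b$, where $y_a\equiv n^{-1/2}\sum_{b\le a}|v_b|h_{ab}$ does not depend on $x$. By the law of large numbers, uniformly in $v$ and $x$,
$$
|y_a|^2=\nu_a\sum_{b\le a}|v_b|^2+o_P(1),\qquad|\tilde y_b|^2=\pi_b\sum_{a\ge b}|x_a|^2+o_P(1).
$$
Let $\varphi_a\equiv\varphi(\pi_1+\dots+\pi_a)$, with $\varphi_0=1$, and define $g_b$ by $\pi_bg_b=1/\varphi_{b-1}-1/\varphi_b$. Then $g_b$ has sign $\varepsilon$, and
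$$
\sum_bg_b|\tilde y_b|^2=\sum_a|x_a|^2(1-1/\varphi_a)+o_P(1).
$$
The inequality $2|v_b'\tilde y_b|\le|v_b|^2/|g_b|+|g_b||\tilde y_b|^2$ now gives
$$
\varepsilon(2B-|x|^2)\le\varepsilon\Big\{\sum_a\Big(2x_a'y_a-\frac{|x_a|^2}{\varphi_a}\Big)+\sum_b\frac{|v_b|^2}{g_b}\Big\}+o_P(1).
$$
The expression in braces is maximized at $x_a=\varphi_ay_a$, which lies in the ball with probability tending to one. By (A.1), the maximum is
$$
\sum_b|v_b|^2\Big(\frac1{g_b}+\sum_{a\ge b}\nu_a\varphi_a\Big)+o_P(1)=v'Ev+O(1/K)+o_P(1).
$$
Also $\max_x(2x'Z^+v-|x|^2)=|Z^+v|^2$ for all $v$, with probability tending to one.

Take $\omega=(|x|^2+v'Ev)/2$, and apply the first comparison if $\varepsilon=1$ and the second if $\varepsilon=-1$. It follows that $\lambda_{\max}(\varepsilon(Z'Z-E))\le CK^{-1/2}$ with probability tending to one. Since $K$ is arbitrary and $\|Z\|$ has bounded moments, the claim follows.

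**Part (ii).** Put $R\equiv(E-Z'Z)^{-1}$ and $H\equiv I+ZRZ'$. Choose a cutoff $\chi(Z)\in[0,1]$, with bounded Lipschitz constant, such that:

- $\chi=1$ when $\varepsilon(E-Z'Z)\succeq\eta I$ and $\|Z\|\le3$;
- $\chi=0$ unless $\varepsilon(E-Z'Z)\succeq\eta I/2$ and $\|Z\|\le4$.

Then $\mathbb E\chi\to1$. The functions $\chi R_{jj}$ and $\chi H_{ii}$ are bounded and Lipschitz in $Z$, so their variances are $O(1/n)$ by the Gaussian Poincaré inequality. Call their means $g_j$ and $r_i$. Then $\mathbb E[\chi H_{ii}R_{jj}]=r_ig_j+o(1)$ uniformly in $i$ and $j$.

For $j\le\ell_i$, Gaussian integration by parts gives
$$
\mathbb E[\chi Z_{ij}(ZR)_{ij}]=\frac1n\mathbb E\big[\chi H_{ii}R_{jj}+\chi(ZR)_{ij}^2+(\partial_{ij}\chi)(ZR)_{ij}\big].
$$
Summed over one row or one column, the last two terms contribute $O(1/n)$. Moreover,
$$
\sum_iZ_{ij}(ZR)_{ij}=e_jR_{jj}-1,\qquad\sum_jZ_{ij}(ZR)_{ij}=H_{ii}-1 .
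$$
Hence, uniformly in $i$ and $j$,
$$
g_j\Big(e_j-\frac1n\sum_{i:\,\ell_i\ge j}r_i\Big)=1+o(1),\qquad
r_i\Big(1-\frac1n\sum_{j\le\ell_i}g_j\Big)=1+o(1).\tag{A.2}
$$

The numbers $\varepsilon g_j$ are bounded above and bounded away from zero. The second parenthesis in (A.2) is bounded below by a positive constant. For $\varepsilon=-1$ this is because $g_j<0$, and for $\varepsilon=1$ it is because $\mathbb E\chi\le r_i\le C$. Therefore
$$
\varphi(t)\equiv\Big(1-\int_0^tg_{\lceil nu\rceil}\,du\Big)^{-1}
$$
is admissible with sign $\varepsilon$ and has a bounded Lipschitz constant. It satisfies $\varphi^2/\dot\varphi=1/g_{\lceil nt\rceil}$ and $r_i=\varphi(\ell_i/n)+o(1)$. The first equation in (A.2), together with (A.1), completes the proof. ∎

### A.3. Proof of Proposition 3.1

Primes denote derivatives in $s$. The functions $1/Q$, $t/G$ and $tQ$ are smooth on $[0,s_c]$, and the last two are positive there. From (3.1), $Q^2=G^{-2}+2(1+\xi^2)>2$. Differentiating this identity, with $\xi'=1-\xi^2$, gives
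$$
Q\,(Q+\xi)'=Q^3-(1+3\xi^2)Q+2\xi(1-\xi^2)=(Q-2\xi)\{(Q+\xi)^2-1\}.\tag{A.3}
$$
Define
$$
M\equiv P_\varepsilon\,G^2(1-\varepsilon\xi)^2/t .
$$
This function does not depend on $\varepsilon$. It is smooth, equals $1$ at $s=0$, and vanishes at $s=s_c$. Logarithmic differentiation of the definitions, using (A.3) for $f_\varepsilon$, yields
$$
\begin{aligned}
\frac{t'}t&=-Q+\frac{2(1+\xi^2)}Q=-\frac1{QG^2},&\qquad
\frac{P_\varepsilon'}{P_\varepsilon}&=2(\varepsilon-\xi)+\frac{2(1-\xi^2)}Q,\\
\frac{M'}M&=-\frac{(Q+2\xi)^2}Q,&
\frac{f_\varepsilon'}{f_\varepsilon}&=-\frac{(\varepsilon-\xi)(Q+2\xi)}Q .
\end{aligned}\tag{A.4}
$$
In particular, $t'=(t/G)/G'<0$ on $[0,s_c]$, which confirms that $s\mapsto t$ is a diffeomorphism. Further, $f_\varepsilon$ is smooth and positive, and
$$
\Delta_\varepsilon\equiv\frac{f_\varepsilon}{\dot f_\varepsilon}=\frac{t}{G^2(\varepsilon-\xi)(Q+2\xi)}
$$
is smooth, nonzero and of sign $\varepsilon$. So $\varphi_\varepsilon$ is admissible. By smooth dependence on $c$, it meets the uniform bounds of Proposition 2.2(i) under (A3).

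**Part (i).** Since $f_\varepsilon=G^2(Q+\xi-\varepsilon)(1-\varepsilon\xi)^2/M$, we have
$$
f_+\Delta_+-f_-\Delta_-=\frac{2t}M,\qquad f_--f_+=\frac{2G^2b}M,\qquad\text{where }b\equiv2\xi Q+1+3\xi^2 .
$$
Thus
$$
\mathcal Ef_+-\mathcal Ef_-=\frac{2t}M-2\int_t^c(f_--f_+)\,dt-(1-c)(f_--f_+)\big|_{t=c}.
$$
At $s=0$, this equals $2c-2(1-c)G(0)^2=0$. By (A.4), $t'/t-M'/M=2b/Q$, so its derivative in $s$ is
$$
\frac{4tb}{MQ}+\frac{4G^2b}{M}\,t'=0 .
$$
Hence $\mathcal Ef_+=\mathcal Ef_-$. The operator $\mathcal E$ is homogeneous of degree one, and at $s=s_c$ we have $f_-/f_+=P_+/P_-=e^{4s_c}$. This gives $\mathcal E\varphi_+=\kappa(c)\mathcal E\varphi_-$. Positivity holds because no term of $\mathcal E\varphi_+$ is negative and the first is positive.

**Part (ii).** Take $\mu\equiv\dot M$, which is a probability density on $[0,c]$. Let $a_\varepsilon$ be the value of $P_\varepsilon$ at $t=0$, so that $a_+/a_-=\kappa(c)$. We claim that
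$$
\mu\Delta_\varepsilon^2=P_\varepsilon,\qquad\dot P_\varepsilon+2\mu\Delta_\varepsilon+2M=0 .\tag{A.5}
$$
The first identity follows from $\mu=M(Q+2\xi)^2G^2/t$. Multiplied by $t'/(2P_\varepsilon)$, the left side of the second becomes
$$
(\varepsilon-\xi)+\frac{1-\xi^2}Q-\frac{(\varepsilon-\xi)(Q+2\xi)}Q-\frac{(1-\varepsilon\xi)^2}Q,
$$
which is zero.

For admissible $\varphi$, Fubini's theorem and (A.5) give
$$
\begin{aligned}
\int_0^c\mu\,\mathcal E\varphi
&=\int_0^c\Big(\frac{\mu\varphi^2}{\dot\varphi}+2M\varphi\Big)+(1-c)\varphi(c)\\
&=\int_0^c\frac{\mu(\varphi-\Delta_\varepsilon\dot\varphi)^2}{\dot\varphi}-\int_0^c\frac d{dt}(P_\varepsilon\varphi)+(1-c)\varphi(c).
\end{aligned}
$$
Since $P_\varepsilon=1-c$ at $t=c$, the last two terms add up to $a_\varepsilon$. The first term has the sign of $\dot\varphi$. ∎

### A.4. Proof of Proposition 4.1

Both estimators are rotation-equivariant, so we may take $S$ diagonal. Let $q_1,\dots,q_p$ be the Gram–Schmidt vectors of the columns of $S^{1/2}O$. Then
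$$
\widetilde S=S^{1/2}\sum_jw(j/n)\,\mathbb E[q_jq_j']\,S^{1/2},
$$
where expectations in this proof are taken with $S$ fixed. Each $\mathbb E[q_jq_j']$ is diagonal, by sign symmetry. Put $\Pi_k\equiv\sum_{j\le k}q_jq_j'$. Then $F_i(k)\equiv\mathbb E(\Pi_k)_{ii}$ is the distribution function of a random index $J_i$, and $\widetilde S_{ii}=\lambda_i\mathbb E\,w(J_i/n)$.

Let $h(x)\equiv x/(1+x)$ and $m\equiv p^{3/4}$. We first show that
$$
nN(\gamma)\le k-m\quad\Longrightarrow\quad F_i(k)\ge h(\lambda_i/\gamma)-Cp^{-1/4}.\tag{A.6}
$$
In distribution, $\Pi_k$ projects onto the range of $S^{1/2}\Gamma$, where $\Gamma$ is $p\times k$ with independent standard normal rows $z_l'$. Put
$$
\delta\equiv m\gamma,\qquad H\equiv\delta I+\sum_l\lambda_lz_lz_l',\qquad H_l\equiv H-\lambda_lz_lz_l',\qquad x_l\equiv z_l'H_l^{-1}z_l .
$$
The Sherman–Morrison formula gives
$$
(\Pi_k)_{ii}\ge\lambda_iz_i'H^{-1}z_i=h(\lambda_ix_i),\qquad k=\delta\operatorname{Tr}H^{-1}+\sum_lh(\lambda_lx_l).
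$$

Let $\vartheta\equiv\mathbb E\operatorname{Tr}H^{-1}$. By interlacing, $\vartheta\le\mathbb Ex_l\le\vartheta+1/\delta$. If $\vartheta+1/\delta<1/\gamma$, Jensen's inequality would give $k<m+nN(\gamma)$, which is excluded. Hence $\mathbb Ex_i\ge(m-1)/\delta$.

Changing one row changes $\operatorname{Tr}H_i^{-1}$ by at most $1/\delta$. Conditioning on $H_i$ and using the Efron–Stein inequality, we get
$$
\operatorname{Var}x_i\le2\,\mathbb Ex_i/\delta+p/\delta^2\le Cp^{-1/2}(\mathbb Ex_i)^2 .
$$
It follows that $\mathbb E[1-\gamma x_i]_+\le Cp^{-1/4}$. Since $h(\lambda x)\ge h(\lambda/\gamma)-[1-\gamma x]_+$, this proves (A.6).

The matrix $I-\Pi_k$ projects onto the image under $S^{-1/2}$ of a uniformly distributed subspace of dimension $p-k$. Applying (A.6) to $S^{-1}$, $p-k$ and $1/\gamma$ gives
$$
nN(\gamma)\ge k+m\quad\Longrightarrow\quad F_i(k)\le h(\lambda_i/\gamma)+Cp^{-1/4}.\tag{A.7}
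$$

Let $\gamma_i^*$ be a random variable with density $\lambda_i/(\lambda_i+\gamma)^2$ on $(0,\infty)$. Then $\widehat d_i=\lambda_i\mathbb E\,w(N(\gamma_i^*))$, and $\mathbb P\{N(\gamma_i^*)\le N(\gamma)\}=h(\lambda_i/\gamma)$. By (A.6) and (A.7), the laws of $J_i/n$ and $N(\gamma_i^*)$ are within Lévy distance $Cp^{-1/4}$. Both are supported in $[0,c]$, where $w$ is Lipschitz. Hence $|\widehat d_i-\widetilde S_{ii}|\le Cp^{-1/4}\lambda_i$. ∎

### A.5. Proof of Theorem 4.1 and Corollary 4.1

**Part (i).** The function $\Phi(A)\equiv[\lambda_{\max}(A)-\kappa(c)]_++[1-\lambda_{\min}(A)]_+$ is convex and Lipschitz. In distribution, $TDT'$ has the spectrum of $D^{1/2}Z'ZD^{1/2}$. So Propositions 2.2(i) and 3.1(i) give $\mathbb E\Phi(TDT')\to0$.

For every fixed $O$ and $\Sigma$, the matrix $\Sigma^{-1/2}OL_ODL_O'O'\Sigma^{-1/2}$ also has, in distribution, the spectrum of $TDT'$. Jensen's inequality and Proposition 4.1 now yield
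$$
\mathbb E\Phi(\Omega)\le\mathbb E\Phi(TDT')+Cp^{-1/4}\,\mathbb E\|X'X/n\|.
$$
The right side does not depend on $\Sigma$ and tends to zero.

**Part (ii).** Suppose that the claim fails. By Proposition 2.1(i), along a subsequence there are nonrandom $A\succ0$ for which $\operatorname{cond}(TAT')\le\kappa(c)-\delta$ has probability bounded away from zero. Since $\operatorname{cond}(TT')$ is bounded in probability, $\operatorname{cond}(A)$ is bounded. Normalize $\|A\|=1$.

Let $u$ and $l$ be the expected largest and smallest eigenvalues of $TAT'$. These eigenvalues are distributed as squared singular values of $ZA^{1/2}$, so they concentrate. Hence $u/l\le\kappa(c)-\delta+o(1)$, and $l$ is bounded away from zero.

For a diagonal sign matrix $J$, the matrices $JTJ$ and $T$ have the same law. The diagonal part $A_0$ of $A$ is the average of $JAJ$ over all such $J$. Convexity of $\lambda_{\max}$ and concavity of $\lambda_{\min}$ give
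$$
\mathbb E\lambda_{\max}(TA_0T')\le u,\qquad\mathbb E\lambda_{\min}(TA_0T')\ge l .
$$
Fix $\eta>0$. By concentration again, Proposition 2.2(ii) applies to $uA_0^{-1}+2\eta I$ with $\varepsilon=1$, and to $lA_0^{-1}-2\eta I$ with $\varepsilon=-1$. Put $\bar e\equiv\int_0^c\mu(t)/A_{\lceil nt\rceil,\lceil nt\rceil}\,dt$. Proposition 3.1(ii) gives
$$
u\bar e+2\eta\ge a_+-o(1),\qquad l\bar e-2\eta\le a_-+o(1).
$$
Since $\eta$ is arbitrary, $u/l\ge\kappa(c)-o(1)$. This is a contradiction.

**The corollary.** Every estimator satisfies $\operatorname{err}\ge(\operatorname{cond}-1)/(\operatorname{cond}+1)$, so part (ii) gives the lower bound. The loss of $2\widehat S/(\kappa(c)+1)$ is at most $(\kappa(c)-1)/(\kappa(c)+1)+\Phi(\Omega)$, so part (i) gives the upper bound. ∎

### A.6. Proof of Theorem 4.2

It suffices to treat an arbitrary sequence of matrices $\Sigma$ along which $c$ converges. Put $W\equiv X'X/n$. By Bai and Yin (1993), the extreme eigenvalues of $W$ converge to $(1\pm\sqrt c)^2$. We work on the event that its spectrum lies in a fixed compact subset of $(0,\infty)$.

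For $0\preceq B\preceq I$, define
$$
\Psi(W,B)\equiv B(BW^{-1}B+I-B^2)^{-1}B .
$$
Both inverted matrices have spectrum in a fixed compact subset of $(0,\infty)$. Therefore $\Psi$ is a limit of self-adjoint polynomials in $W$ and $B$, uniformly in the arguments and the dimension. In particular, it is uniformly continuous. With $B_\gamma\equiv(I+\Sigma/\gamma)^{-1/2}$, we have $\Psi(W,B_\gamma)=\Sigma^{-1/2}\gamma S(S+\gamma I)^{-1}\Sigma^{-1/2}$. This identity and integration by parts in (4.2) give
$$
\Omega=w(0)W+\int_0^c\dot w(t)\,\Psi(W,B_{N^{-1}(t)})\,dt,\qquad
N(\gamma)=c-\frac1n\operatorname{Tr}[W^{-1}\Psi(W,B_\gamma)].\tag{A.8}
$$

*Step 1: replacing $N$ by a nonrandom function.* Let $\bar N$ be the expectation of $N$ under normality. Fix any sequence of values $\gamma$, and clip the eigenvalues of $\Sigma/\gamma$ to $[\eta,1/\eta]$. This changes $B_\gamma$ by at most $\sqrt\eta$, so it changes $N(\gamma)$ by an amount that vanishes with $\eta$.

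Along any subsequence on which the clipped spectral distribution converges, the Marčenko–Pastur theorem [Silverstein (1995)] gives the clipped version of $N(\gamma)$ a nonrandom limit that does not depend on the law of the entries. So $N(\gamma)-\bar N(\gamma)\to0$ in probability. The convergence is uniform in $\gamma$, because both functions are monotone and $\bar N$ is continuous. Since $w$ is Lipschitz, replacing $N$ by $\bar N$ in (4.2) changes $\Omega$ by $o_P(1)$, under either law.

*Step 2: reduction to a polynomial.* We make three further approximations.

- Replace $\bar N^{-1}(t)$ in (A.8) by its value at the midpoint of each of $K$ equal intervals. The error is $O(1/K)$, because $\gamma/(\lambda+\gamma)$ is monotone in $\gamma$ and $\dot w$ is bounded.
- Truncate the entries of $X$ at a large fixed level and restandardize them. By Bai and Yin (1993), applied to the difference, this changes $X/\sqrt n$ by an arbitrarily small amount in norm.
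- Replace $\Psi$ by a polynomial.

For any $\eta>0$, under either law and with probability tending to one, $\Omega$ is then within $\eta$ of a self-adjoint polynomial $\mathcal P$ of fixed degree in $X/\sqrt n$, its transpose and bounded nonrandom matrices. The polynomial is the same for both laws, and the nonnormal entries are now bounded. By Theorem 4.1(i), in the normal case the spectrum of $\mathcal P$ lies within $2\eta$ of $[1,\kappa(c)]$ with probability tending to one.

*Step 3: comparison of spectra.* By self-adjoint linearization [Anderson (2013)], for real $z$ the matrix $\mathcal P-zI$ is a Schur complement in a self-adjoint block matrix $\mathcal L_z$ that is affine in $X/\sqrt n$. The number of blocks is fixed, and the eliminated block has a polynomial inverse. For bounded $z$, therefore,
$$
\|(\mathcal P-zI)^{-1}\|\le\|\mathcal L_z^{-1}\|\le C\big(1+\|(\mathcal P-zI)^{-1}\|\big).\tag{A.9}
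$$

We use the spectrum universality theorem of Brailovskaya and van Handel (2024). Let $\mathcal L$ be a self-adjoint $d\times d$ matrix such that $\mathcal L-\mathbb E\mathcal L$ is a sum of independent centered self-adjoint terms, each of norm at most $r$. Put
$$
\sigma^2\equiv\|\mathbb E(\mathcal L-\mathbb E\mathcal L)^2\|,\qquad\sigma_*^2\equiv\sup_{|x|=|y|=1}\operatorname{Var}(x^*\mathcal Ly).
$$
With probability at least $1-de^{-\tau}$, the spectrum of $\mathcal L$ is within Hausdorff distance $C(\sigma_*\tau^{1/2}+r^{1/3}\sigma^{2/3}\tau^{2/3}+r\tau)$ of the spectrum of the Gaussian matrix with the same mean and covariance.

For $\mathcal L_z$, we have $d=O(n)$ and $\sigma=O(1)$, while $\sigma_*$ and $r$ are $O(n^{-1/2})$. With $\tau=2\log d$, the distance is $o_P(1)$.

Now let $z$ be at distance at least $3\eta$ from $[1,\kappa(c)]$. By (A.9), $\|\mathcal L_z^{-1}\|$ is bounded in the normal case, hence also in the nonnormal case, with probability tending to one. So the spectrum of $\mathcal P$ stays a fixed positive distance from $z$, uniformly over such $z$ in a bounded range. A finite grid of values $z$ completes the proof. ∎

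### A.7. Proof of Proposition 5.1

Put $a(s)\equiv\{2(1+\xi^2)\}^{1/2}\in[\sqrt2,2)$ and $G_0\equiv G(0)$. From $-G'\ge(1+2G^2)^{1/2}$ we get
$$
s_c\le2^{-1/2}\operatorname{arsinh}(\sqrt2G_0)<\operatorname{arsinh}G_0=\operatorname{artanh}\sqrt c .
$$
This is the first claim in (i). Differentiating $\operatorname{arsinh}(2G)$ gives
$$
2s_c-\operatorname{arsinh}(2G_0)=\int_0^{s_c}\Big(2-2\sqrt{\frac{1+a^2G^2}{1+4G^2}}\Big)ds .
$$
The integrand lies between $0$ and $2-a(s)$. As $c\to1$, we have $s_c\to\infty$ and $G(s)\to\infty$ for each fixed $s$, so the integrand tends to $2-a(s)$. An antiderivative of $a$ is
$$
2\operatorname{artanh}\big(\sqrt2\,\xi/\sqrt{1+\xi^2}\big)-\sqrt2\operatorname{arsinh}\xi ,
$$
and therefore
$$
\int_0^\infty(2-a)\,ds=\sqrt2\log(1+\sqrt2)-\log2=\tfrac12\log(K_0/16).
$$
Since $\exp\{2\operatorname{arsinh}(2G_0)\}=(2\sqrt c+\sqrt{1+3c})^2/(1-c)$, the second claim in (i) follows. Part (ii) follows by dominated convergence.

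For (iii), note that $s_c\le G_0$, so that $a^2=2+O(G_0^2)$ on $[0,s_c]$. Hence $s_c=G_0-G_0^3/3+O(G_0^5)$. Substituting $G_0=c^{1/2}+c^{3/2}/2+O(c^{5/2})$ gives the expansion. ∎

### A.8. Proof of Theorem 5.1

The case $p=1$ is trivial, so let $p\ge2$. Put $k_j\equiv n-j+1$ and $k\equiv k_p$. Let $T_{(j)}$ be the leading $j\times j$ block of $T$, and write the last row of $T$ as $(g',T_{pp})$.

*Lower bounds.* Write $A=RR'$ with $R$ lower triangular, and let $u$ be the last coordinate vector. Then
$$
\operatorname{cond}(TAT')\ge|TRu|^2\,|u'(TR)^{-1}|^2=1+|(g+T_{pp}v)'T_{(p-1)}^{-1}|^2
$$
for a nonrandom vector $v$ that depends on $R$. By Anderson's inequality for the normal vector $g$, the right side is stochastically at least
$$
V\equiv1+|g'T_{(p-1)}^{-1}|^2\sim1+\chi^2_{p-1}/\chi^2_{k+1},
$$
where the two chi-squared variables are independent. We have $\mathbb E\log V=\log(n/k)+O(1)$. Applying Proposition 2.1(i) with $\ell=\min(\log,m)$ and letting $m\to\infty$ gives the minimax lower bound.

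For $S$, use $\operatorname{cond}(TT')\ge T_{11}^2\,|u'T^{-1}|^2=T_{11}^2V/T_{pp}^2$. The expected logarithm of the right side is $2\log(n/k)+O(1)$.

*Upper bounds.* Proposition A.3 of Halko, Martinsson and Tropp (2011) implies that $\mathbb P\{\|T_{(j)}^{-1}\|\ge x\,en/k_j\}\le1/x$ for $x\ge1$ and $j\ge2$. Hence
$$
\mathbb E\|T_{(j)}^{-1}\|^{1/2}\le C(n/k_j)^{1/2},\tag{A.10}
$$
and the case $j=1$ follows from the case $j=2$. Taking $j=p$ and using Jensen's inequality gives the upper bound for $S$.

Now let $D=\operatorname{Diag}(k_j^{-3/2})$, and group the indices according to $2^rk\le k_j<2^{r+1}k$ for $r\ge0$. The columns of $Z$ in group $r$ form a matrix with $O(2^rk)$ nonzero rows and columns. So
$$
\mathbb E\lambda_{\max}(TDT')\le C\sum_r(2^rk)^{-3/2}\,\frac{2^rk}n\le\frac C{n\sqrt k}.
$$
The rows of $T^{-1}$ in a nonempty group $r$ form a matrix of norm at most $\|T_{(j_r)}^{-1}\|$, where $j_r$ is the largest index in the group. By (A.10) and the subadditivity of $x^{1/4}$,
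$$
\mathbb E\lambda_{\min}(TDT')^{-1/4}\le C\sum_r\Big\{(2^rk)^{3/2}\frac{n^2}{(2^rk)^2}\Big\}^{1/4}\le C\Big(\frac{n^2}{\sqrt k}\Big)^{1/4}.
$$
The functions $\lambda_{\max}$ and $\lambda_{\min}^{-1/4}$ are convex, so both bounds carry over to $\Sigma^{-1/2}\widetilde S\Sigma^{-1/2}$. Jensen's inequality then gives $\mathbb E\log\operatorname{cond}(\widetilde S,\Sigma)\le\log(n/k)+C$. ∎

## References

Adamczak, R., Litvak, A., Pajor, A. and Tomczak-Jaegermann, N. (2010). Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles. *J. Amer. Math. Soc.* **23**.

Anderson, G. W. (2013). Convergence of the largest singular value of a polynomial in independent Wigner matrices. *Ann. Probab.* **41**.

Bai, Z. D. and Yin, Y. Q. (1993). Limit of the smallest eigenvalue of a large dimensional sample covariance matrix. *Ann. Probab.* **21**.

Bondar, J. V. and Milnes, P. (1981). Amenability: A survey for statistical applications of Hunt–Stein and related conditions on groups. *Z. Wahrsch. Verw. Gebiete* **57**.

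Brailovskaya, T. and van Handel, R. (2024). Universality and sharp matrix concentration inequalities. *Geom. Funct. Anal.* **34**.

Cai, T. T., Zhang, C.-H. and Zhou, H. H. (2010). Optimal rates of convergence for covariance matrix estimation. *Ann. Statist.* **38**.

Dereziński, M., Liang, F., Liao, Z. and Mahoney, M. W. (2020). Precise expressions for random projections: Low-rank approximation and randomized Newton. *Adv. Neural Inf. Process. Syst.* **33**.

Donoho, D. L., Gavish, M. and Johnstone, I. M. (2018). Optimal shrinkage of eigenvalues in the spiked covariance model. *Ann. Statist.* **46**.

Donoho, D. L. and Ghorbani, B. (2018). Optimal covariance estimation for condition number loss in the spiked model. arXiv:1810.07403.

Gordon, Y. (1985). Some inequalities for Gaussian processes and applications. *Israel J. Math.* **50**.

Graczyk, P. and Ishi, H. (2014). Riesz measures and Wishart laws associated to quadratic maps. *J. Math. Soc. Japan* **66**.

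Halko, N., Martinsson, P.-G. and Tropp, J. A. (2011). Finding structure with randomness: Probabilistic algorithms for constructing approximate matrix decompositions. *SIAM Rev.* **53**.

James, W. and Stein, C. (1961). Estimation with quadratic loss. *Proc. Fourth Berkeley Symp. Math. Statist. Probab.* **1**.

Kiefer, J. (1957). Invariance, minimax sequential estimation, and continuous time processes. *Ann. Math. Statist.* **28**.

Ledoit, O. and Wolf, M. (2012). Nonlinear shrinkage estimation of large-dimensional covariance matrices. *Ann. Statist.* **40**.

Ledoit, O. and Wolf, M. (2018). Optimal estimation of a large-dimensional covariance matrix under Stein's loss. *Bernoulli* **24**.

Ledoit, O. and Wolf, M. (2021). Shrinkage estimation of large covariance matrices: Keep it simple, statistician? *J. Multivariate Anal.* **186**.

Lehner, F. (1999). Computing norms of free operators with matrix coefficients. *Amer. J. Math.* **121**.

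Silverstein, J. W. (1995). Strong convergence of the empirical distribution of eigenvalues of large-dimensional random matrices. *J. Multivariate Anal.* **55**.

Takemura, A. (1984). An orthogonally invariant minimax estimator of the covariance matrix of a multivariate normal population. *Tsukuba J. Math.* **8**.

Yekutieli, D., Xiang, D., Wallin, J. and Bogdan, M. (2026). Hierarchical Bayesian estimation of covariance matrices. arXiv:2606.24751.
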